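\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{Beltrami Packets and Exponentially Decaying Solutions of the Three-Dimensional Navier-Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the unforced incompressible Navier-Stokes equations in $\R^3$ have nonzero solutions with Schwartz initial velocity whose energy decays exponentially. Examples of this kind were known in even dimensions. Our solutions can be arbitrarily large: they approximate any Beltrami flow that vanishes at infinity, and their initial data are dense among all data with global strong solutions. We also prove that exponential decay is impossible when the initial vorticity is exponentially localized.
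\end{abstract}

\section{Introduction}

How fast can the energy of a viscous fluid filling the whole space decay? In the plane it can decay exponentially, even for a rapidly decreasing initial velocity. A radial vorticity solves the heat equation, and one may take its Fourier transform to vanish near the origin \cite{S91}. Similar flows exist in every even dimension \cite{SSS}, but they have no counterpart in $\R^3$. Whether a localized three-dimensional (3D) flow can decay exponentially, or just faster than every power of $t$, is a question that goes back to Schonbek's work on lower bounds \cite{S91}; see \cite{B04} and the survey \cite{BS}.

In this paper we answer this question positively. We build on the idea of Lei, Lin and Zhou \cite{LLZ} that a field of one helicity whose spectrum lies in a thin shell has an almost trivial nonlinearity, however large it is. Such fields serve here both as the main part of the solution and as correctors which remove the algebraic tail of its initial velocity.

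We normalize the viscosity to $1$ and write the equations as
\begin{equation}\label{NS}
\partial_tu-\Delta u=\PP(u\times\omega),\qquad \nabla\cdot u=0,\qquad u(0,x)=u_0(x),\qquad x\in\R^3,
\end{equation}
where $\omega=\curl u$ and $\PP$ is the Leray projection. A \textit{global strong solution} is a solution in $C([0,\infty);H^1)\cap L^2_{\rm loc}([0,\infty);H^2)$. It is unique, it is smooth if $u_0$ belongs to the Schwartz class $\cS$, and it satisfies
\begin{equation}\label{energy}
\frac{d}{dt}\|u\|_{L^2}^2=-2\|\nabla u\|_{L^2}^2 .
\end{equation}
We use the following classical facts. If the initial value of a global strong solution lies in $H^k$, $k\geq1$, then
\begin{equation}\label{classical}
u\in C([0,\infty);H^k),\quad \int_0^\infty\big(\|\nabla u\|_{H^k}^2+\|u\|_{L^\infty}^2\big)dt<\infty,\quad \lim_{t\to\infty}\|u(t)\|_{H^k}=0.
\end{equation}
Indeed, by \eqref{energy} the product $\|u\|_{L^2}\|\nabla u\|_{L^2}$ is small at some time, and from then on the small data theory applies. For the decay in $L^2$ see \cite{Kato}.

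The \textit{spectrum} of a field is the support of its Fourier transform. As in \cite{CM,LLZ}, set
$$D=\sqrt{-\Delta},\qquad \Pi_\pm=\tfrac12\big(\PP\pm D^{-1}\curl\big),\qquad u_\pm=\Pi_\pm u.$$
If $\curl b=b$, then the Beltrami flow $e^{-t}b$ solves the Navier-Stokes equations. It decays exponentially, but its energy is infinite unless $b=0$. We say that a finite energy solution has \textit{Beltrami decay at frequency $\lambda>0$} if, as $t\to\infty$,
\begin{equation}\label{BD}
\begin{gathered}
\|u(t)\|_{H^1}=O(e^{-\lambda^2t}),\qquad t^{-1}\log\|u(t)\|_{L^2}\to-\lambda^2,\\
\|\curl u-\lambda u\|_{L^2}=o\big(\|u\|_{L^2}\big),\qquad \|u_-(t)\|_{H^1}=O(e^{-1.1\lambda^2t}).
\end{gathered}
\end{equation}
Our main result is the following.

\begin{thm}[Exponential Decay]\label{thm-1}
Let $b\neq0$ satisfy $\curl b=b$ in $\R^3$ and $b(x)\to0$ as $|x|\to\infty$. For every $\varepsilon>0$ and every integer $j\geq0$ there is a divergence-free $u_0\in\cS(\R^3)$ such that \eqref{NS} has a global strong solution $u$ with Beltrami decay at frequency $1$, and
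$$\|u(t)-e^{-t}b\|_{W^{j,\infty}}\leq\varepsilon e^{-0.9t}\qquad\text{for all }t\geq0 .$$
\end{thm}

No symmetry or smallness is required of $b$. Since $\|e^{\Delta}u_0\|_{L^\infty}\geq e^{-1}\|b\|_{L^\infty}-\varepsilon$, the data can be arbitrarily large in $\dot B^{-1}_{\infty,\infty}$. The scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ gives every other exponential rate.

Exponential decay is not confined to a neighbourhood of the Beltrami flows.

\begin{thm}[Density]\label{thm-2}
Let $k\geq2$ be an integer and let $\bar u_0\in H^k$ generate a global strong solution. For every $\varepsilon>0$ and every sufficiently small $\lambda>0$ there is a divergence-free $u_0\in\cS(\R^3)$ with $\|u_0-\bar u_0\|_{H^k}\leq\varepsilon$ which generates a global strong solution with Beltrami decay at frequency $\lambda$.
\end{thm}

\begin{rem}
For Schwartz data one always has $\|u(t)\|_{L^2}=O(t^{-5/4})$; see Schonbek \cite{S85} and Wiegner \cite{W}. Miyakawa and Schonbek \cite{MS} characterized the solutions that beat this rate, and Gallay and Wayne \cite{GW} identified the small ones with an invariant manifold. To our knowledge, the fastest rate obtained before in $\R^3$ for rapidly decreasing velocities is Brandolese's $O(t^{-13/4})$, for flows with icosahedral symmetry \cite{B04}. Brandolese and Okabe \cite{BO} improve on the generic rate by means of an external force. On the torus every solution of mean zero decays exponentially, and the rates were described by Foias and Saut \cite{FS}. Exponentially decaying solutions were also studied by Scarpellini \cite{Sc} and Skal\'ak \cite{Sk}. If the velocity is not required to be localized, small ones follow from the classical Lyapunov-Perron method, and we claim no novelty for that.
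\end{rem}

\begin{rem}
The vorticity of our solutions lies in $L^2(\langle x\rangle^mdx)$ for all $m$ and all $t$. We do not claim that the velocity stays in $\cS$ for $t>0$. In general it spreads instantly \cite{DS,BM}, and we leave open whether some 3D flow avoids this.
\end{rem}

The Schwartz class cannot be replaced by $C_0^\infty$, or by any class of exponentially localized fields.

\begin{thm}[Rigidity]\label{thm-3}
Let $u$ be a global strong solution with $e^{\delta|x|}\curl u_0\in L^2$ for some $\delta>0$. If $\|u(t)\|_{L^2}=O(e^{-\gamma t})$ for some $\gamma>0$, then $u\equiv0$.
\end{thm}

Let us describe the construction. To force exponential decay we integrate the low frequencies backward from $t=\infty$. This determines the low frequencies of $u_0$. Because of the pressure, $u_0$ then has an algebraic tail, unless
\begin{equation}\label{moments}
\int_0^\infty\!\!\int(u\times\omega)\cdot\nabla h\,dxdt=0\qquad\text{for every harmonic polynomial }h.
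\end{equation}
Conditions of this type appear in \cite{DS,BM,MS}. There are infinitely many, and symmetry removes only some of them. We impose them one degree at a time, in the manner of Borel's lemma, by adding Beltrami wave packets of width $R\gg1$. A packet of $L^2$ size $R^{1-n/2}$ changes the moments of degree $n$ by an amount of order one through its Reynolds stress. Yet for large $n$ it is small in any given Schwartz seminorm. Its linear interaction with the existing solution could be far larger than this stress, and we cancel that interaction exactly by counting dimensions.

The use of Beltrami waves to produce a prescribed stress comes from De Lellis and Sz\'ekelyhidi \cite{DLS}. Modulated data were used by Brandolese \cite{B09} to adjust the leading far field term at finitely many times. For other uses of localized Beltrami fields see Ciampa and Luc\`a \cite{CL}.

Section 2 sets up the integral equation for decaying solutions and ends with the proof of Theorem \ref{thm-3}. In section 3 we correct the data by Beltrami packets. Theorems \ref{thm-1} and \ref{thm-2} are proved in section 4.

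\section{Structure of Exponentially Decaying Solutions}

Fix an integer $k\geq2$ and a number $0<\lambda\leq1$, and put $a=0.9\lambda^2$. Let $\chi(\xi)=\chi_1(\xi/\lambda)$, where $0\le\chi_1\le1$ is a smooth radial function equal to $1$ for $|\xi|^2\leq1.2$ and to $0$ for $|\xi|^2\geq1.4$. We also write $\chi$ for the Fourier multiplier with this symbol. Define $\cK=\cK^{\hi}+\cK^{\lo}$ by
$$\cK^{\hi}f(t)=\int_0^te^{(t-s)\Delta}(1-\chi)f(s)ds,\qquad \cK^{\lo}f(t)=-\int_t^\infty e^{(t-s)\Delta}\chi f(s)ds,$$
so that $(\partial_t-\Delta)\cK f=f$. Let $X$ be the space of divergence-free $w\in C([0,\infty);H^k)$ with
$$\|w\|_X=\|e^{at}w\|_{L^\infty_tH^k}+\|e^{at}\nabla w\|_{L^2_tH^k}<\infty.$$
The same norm taken over $[0,t]$ is denoted by $\|w\|_{X(t)}$. We also put $\|U\|_Y=\|e^{at}U\|_{L^2_tW^{k,\infty}}$. Since $\|w\|_{L^\infty}\lesssim\|\nabla w\|_{H^1}$, we have $\|e^{at}w\|_{L^2_tL^\infty}\lesssim\|w\|_X$. For divergence-free fields set
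$$\cB(w,y)=\cK\PP(w\times\curl y),\qquad \cL_Uw=\cB(U,w)+\cB(w,U),$$
and split $\cL_U=\cL_U^{\hi}+\cL_U^{\lo}$ in the same way as $\cK$. Operator norms are taken on $X$.

\begin{prop}\label{prop-1}
With constants depending only on $k$, one has
\begin{align}
\|e^{t\Delta}g\|_X&\lesssim\|g\|_{H^k}\quad\text{if $g$ has spectrum in }\{|\xi|\geq\lambda\},\label{e1}\\
\|\cK^{\hi}f\|_{X(t)}^2&\lesssim\int_0^te^{2as}\big(\|f\|_{H^{k-1}}^2+\|f\|_{\dot H^{-1}}^2\big)ds,\label{e2}\\
\|\cK f\|_X&\lesssim\min\big\{\|e^{2at}f\|_{L^1_tH^k},\ \lambda^{-1}\|e^{2at}f\|_{L^2_tH^{k-1}}\big\},\label{e3}\\
\|\cB(w,y)\|_X&\lesssim\|w\|_X\|y\|_X,\qquad \|\cL_U\|\lesssim\min\big\{\|U\|_X,\lambda^{-1}\|U\|_Y\big\},\label{e4}\\
\|\cL_U^{\lo}\|&\lesssim\lambda^{\frac12}\|U\|_X,\qquad \|(\cL_U^{\hi})^j\|\leq\frac{\big(C\min\{\|U\|_X,\|U\|_Y\}\big)^j}{\sqrt{j!}}.\label{e5}
\end{align}
\end{prop}
\begin{proof}
For $|\xi|\geq\lambda$ we have $|\xi|^2-a\geq|\xi|^2/10$. Hence a solution of $y'+(|\xi|^2-a)y=\phi$ satisfies
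\begin{equation}\label{ode}
\sup_{s\leq t}|y(s)|^2+|\xi|^2\int_0^t|y|^2ds\lesssim|y(0)|^2+|\xi|^{-2}\int_0^t|\phi|^2ds.
\end{equation}
This gives \eqref{e1} and \eqref{e2}. The bound \eqref{e3} for $\cK^{\hi}$ follows from \eqref{e1} with Minkowski's inequality, and from \eqref{ode} with $|\xi|^{-1}\le\lambda^{-1}$. For the low frequencies,
\begin{equation}\label{low}
\|\cK^{\lo}f(t)\|_{L^2}\leq e^{-2at}\int_t^\infty e^{-0.4\lambda^2(s-t)}e^{2as}\|\chi f(s)\|_{L^2}ds.
\end{equation}
A field with spectrum in $\{|\xi|\leq2\lambda\}$ and $L^2$ norm at most $e^{-2at}$ has $X$ norm $O(1)$. So \eqref{low} completes \eqref{e3}. Together with $\|\chi\PP f\|_{L^2}\lesssim\lambda^{3/2}\|f\|_{L^1}$ it also gives
$$\|\cK^{\lo}\PP f\|_X\lesssim\lambda^{\frac12}\|e^{2at}f\|_{L^2_tL^1}.$$
For $f=w\times\curl y$ the Sobolev inequalities yield
\begin{equation}\label{prod}
\|e^{2at}f\|_{L^2_t(H^{k-1}\cap L^1)}\lesssim\|w\|_X\|y\|_X .
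\end{equation}
Since $L^1\cap L^2\subset\dot H^{-1}$, these bounds and \eqref{e3} give \eqref{e4} and the first part of \eqref{e5}. Finally,
$$\PP(U\times\curl w+w\times\curl U)=-\PP\nabla\cdot(U\otimes w+w\otimes U)$$
has norm at most $C\beta\|w\|_{H^k}$ in $H^{k-1}\cap\dot H^{-1}$, where $\beta$ is either $\|\nabla U\|_{H^k}$ or $\|U\|_{W^{k,\infty}}$. By \eqref{e2}, $\|\cL_U^{\hi}w\|_{X(t)}^2\lesssim\int_0^t\beta(s)^2\|w\|_{X(s)}^2ds$. Iterating this inequality proves the second part of \eqref{e5}.
\end{proof}

We call $u\in X$ an \textit{admissible solution} with \textit{free datum} $g$ if
\begin{equation}\label{IE}
u=e^{t\Delta}g+\cB(u,u),
\end{equation}
where $g\in\cS$ is divergence-free and has spectrum in $\{|\xi|\geq\lambda\}$. Such a $u$ is a global strong solution of \eqref{NS}, with
\begin{equation}\label{u0}
u(0)=g-\PP G,\qquad G=\int_0^\infty e^{-s\Delta}\chi(u\times\omega)(s)ds.
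\end{equation}
We call it \textit{nondegenerate} if $I-\cL_u$ is invertible on $X$.

From now until the end of section 3, constants may depend on $\lambda$ unless we say otherwise. For $m\geq0$ and $R\geq1$ let
$$\rho(x)=\langle x/R\rangle^m,\qquad \|w\|_{m,R}=\|w\|_X+\|e^{at}\rho\curl w\|_{L^\infty_tL^2}.$$
Only the vorticity carries the weight, because the velocity may have a tail.

\begin{prop}\label{prop-2}
With constants independent of $R\geq1$, one has
\begin{equation}\label{w1}
\begin{gathered}
\|\cK\PP f\|_{m,R}\lesssim\|e^{2at}f\|_{L^2_tH^{k-1}}+\|e^{2at}\rho f\|_{L^2_tL^2},\\
\|\cB(w,y)\|_{m,R}\lesssim\|w\|_X\|y\|_{m,R}.
\end{gathered}
\end{equation}
Every admissible solution satisfies $\|u\|_{m,1}<\infty$ for all $m$. If it is nondegenerate, then
\begin{equation}\label{w2}
\|(I-\cL_u)^{-1}y\|_{m,R}\leq C(u,m)\|y\|_{m,R}.
\end{equation}
\end{prop}
\begin{proof}
Write $\|f\|_E=\|e^{2at}f\|_{L^2_tL^2}$, $\|\zeta\|_Z=\|e^{at}\zeta\|_{L^\infty_tL^2}$ and $\cN=\cK\curl$. By \eqref{ode} and \eqref{low}, $\cN$ is bounded from $E$ to $Z$. Its kernel $N(t-s,x-x')$ satisfies
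$$\int|x|\langle x\rangle^m|N(\tau,x)|dx\lesssim\begin{cases}e^{-1.1\lambda^2\tau},&\tau>0,\\ e^{1.5\lambda^2|\tau|},&\tau<0.\end{cases}$$
Indeed, for $0<\tau\leq1$ its entries are first derivatives of the heat kernel plus a bounded family of Schwartz functions. For $\tau\geq1$ and for $\tau<0$, each Schwartz seminorm of its symbol is at most a power of $\langle\tau\rangle$ times $e^{-1.2\lambda^2\tau}$ and $e^{1.4\lambda^2|\tau|}$, respectively. Now
$$|\rho(x)/\rho(x')-1|\lesssim|x-x'|\langle x-x'\rangle^m$$
uniformly in $R\geq1$. By Young's inequality, $\rho\cN\rho^{-1}-\cN$ is bounded from $E$ to $Z$. Therefore
\begin{equation}\label{N}
\|\rho\cN f\|_Z\lesssim\|\rho f\|_E,
\end{equation}
and \eqref{w1} follows from this, \eqref{e3} and \eqref{e4}.

Let $u$ be admissible, and split $u=u^{\rm in}+u^{\rm out}$ into its restrictions to $\{|x|\leq L\}$ and $\{|x|>L\}$. By dominated convergence, $\|e^{at}u^{\rm out}\|_{L^2_tL^\infty}\to0$ as $L\to\infty$. By \eqref{N} we can fix $L$, independent of $R$, so that $\zeta\mapsto\cN(u^{\rm out}\times\zeta)$ has norm at most $\frac12$ both on $Z$ and on $\rho^{-1}Z$. Suppose that $\zeta\in Z$ solves $\zeta=\zeta_0+\cN(u\times\zeta)$. Treating $\zeta_0+\cN(u^{\rm in}\times\zeta)$ as a source and summing the Neumann series, we obtain
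\begin{equation}\label{boot}
\|\rho\zeta\|_Z\leq C(u,m)\big(\|\rho\zeta_0\|_Z+\|\zeta\|_Z\big).
\end{equation}
First take $\zeta=\omega$ and $\zeta_0=e^{t\Delta}\curl g$. The weighted $L^2$ norms of $\zeta_0$ are bounded by powers of $\langle t\rangle$ times $e^{-\lambda^2t}$, so $\|u\|_{m,1}<\infty$. Next let $w=(I-\cL_u)^{-1}y$, so that $\|w\|_X\leq C\|y\|_X$. Taking $\zeta=\curl w$ and $\zeta_0=\curl y+\cN(w\times\omega)$ in \eqref{boot} gives \eqref{w2}.
\end{proof}

For a harmonic polynomial $h$ define
$$\cM_h(w,y)=\int_0^\infty\!\!\int(w\times\curl y)\cdot\nabla h\,dxdt,\qquad h_R(x)=h(x/R).$$
If $\deg h\leq n$, then
\begin{equation}\label{Mb}
|\cM_{h_R}(w,y)|\leq C_hR^{-1}\|w\|_X\|y\|_{n,R}.
\end{equation}
Since $w\times\curl w=\frac12\nabla|w|^2-\nabla\cdot(w\otimes w)$, an integration by parts gives
\begin{equation}\label{stress}
\cM_h(w,w)=\int_0^\infty\!\!\int w\otimes w:\nabla^2h\,dxdt.
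\end{equation}
This is justified when $w$ is rapidly decreasing in $x$, and also when $w$ is admissible and $\deg h\leq2$.

\begin{prop}\label{prop-3}
Let $u$ be an admissible solution with free datum $g$.

{\rm(i)} If $\cM_h(u,u)=0$ for all homogeneous harmonic polynomials of degree at least $2$, then $u(0)\in\cS$.

{\rm(ii)} Let $g=g_*+g^\sharp$, where $g_*=\Pi_+g_*$, the minimum of $|\xi|$ on the spectrum of $g_*$ is $\lambda$, and $g^\sharp$ has spectrum in $\{|\xi|^2\geq1.2\lambda^2\}$. Then $u$ has Beltrami decay at frequency $\lambda$.
\end{prop}
\begin{proof}
(i) By Proposition \ref{prop-2}, $\|\langle x\rangle^m(u\times\omega)(s)\|_{L^1}\leq C_me^{-1.8\lambda^2s}$ for every $m$. Hence the field $G$ in \eqref{u0} satisfies $\widehat G\in C_0^\infty$. The operator $e^{-s\Delta}\chi$ acts as the identity on harmonic polynomials, so $\int G\cdot\nabla h\,dx=\cM_h(u,u)$. This vanishes for every harmonic polynomial; for degree one use \eqref{stress}. Thus $f=\nabla\cdot G$ is orthogonal to all harmonic polynomials.

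Let $p$ be a homogeneous term of the Taylor series of $\widehat f$ at $0$. Write $p=h+|\xi|^2q$ with $h$ harmonic and homogeneous of the same degree. Then $0=\bar h(\partial)p=\bar h(\partial)h$, which forces $h=0$. Consequently, for every $N\geq3$, $\widehat f$ is $|\xi|^2$ times a polynomial plus a smooth function vanishing to order $N$ at $0$. So $|\xi|^{-2}\widehat f\in C^{N-3}$ for every $N$. It follows that $\PP G=G-\nabla\Delta^{-1}f\in\cS$.

(ii) The proof of \eqref{e2} remains valid with $1.1\lambda^2$ in place of $a$, because $1-\chi$ vanishes for $|\xi|^2\leq1.2\lambda^2$. With \eqref{low} and \eqref{prod} this gives
$$\|u(t)-e^{t\Delta}g_*\|_{H^k}=O(e^{-1.1\lambda^2t}).$$
For every $\delta>0$ we have $c_\delta e^{-(\lambda+\delta)^2t}\leq\|e^{t\Delta}g_*\|_{L^2}\leq\|e^{t\Delta}g_*\|_{H^1}\leq Ce^{-\lambda^2t}$. Hence the part of $e^{t\Delta}g_*$ with $|\xi|\geq\lambda+2\delta$ is negligible in $H^1$ compared with $\|e^{t\Delta}g_*\|_{L^2}$. Since $\curl g_*=Dg_*$ and $\Pi_-g_*=0$, all of \eqref{BD} follows.
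\end{proof}

Formula \eqref{u0} reflects the fact that the low frequencies of a decaying solution are determined by its future. If the vorticity is exponentially localized, analytic continuation carries this relation to higher frequencies. This is the reason for Theorem \ref{thm-3}.

\begin{proof}[Proof of Theorem \ref{thm-3}]
We have $\omega_t-\Delta\omega=\curl F$ with $F=u\times\omega$. For $0\leq\sigma\leq\delta$ let $\varrho=e^{\sigma\min(|x|,L)}$ and test with $\varrho^2\omega$. Since $|\nabla\varrho|\leq\sigma\varrho$, we get
\begin{equation}\label{ew}
\frac{d}{dt}\|\varrho\omega\|_{L^2}^2\leq C\big(\sigma^2+\|u\|_{L^\infty}^2\big)\|\varrho\omega\|_{L^2}^2.
\end{equation}
Taking $\sigma=\delta$ and $L\to\infty$, and using \eqref{classical}, we find $\|e^{\delta|x|}\omega(t)\|_{L^2}\leq Ce^{Ct}$. Taking $\sigma=0$ and using \eqref{energy}, we find
$$\|\omega(t+1)\|_{L^2}^2\leq C\int_t^{t+1}\|\omega\|_{L^2}^2ds\leq Ce^{-2\gamma t}.$$
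By interpolation there is $\sigma>0$ such that
\begin{equation}\label{int}
\|e^{\sigma|x|}\omega(t)\|_{L^2}\leq Ce^{-0.9\gamma t},\qquad \|e^{\sigma|x|}F(t)\|_{L^1}\leq Ce^{-1.9\gamma t}.
\end{equation}
The second bound shows that
$$W(\xi)=\lim_{t\to\infty}e^{t|\xi|^2}\widehat\omega(t,\xi)=\widehat\omega(0,\xi)+\int_0^\infty e^{s|\xi|^2}i\xi\times\widehat F(s,\xi)ds$$
is real analytic in the ball $\{|\xi|^2<1.9\gamma\}$. The first shows that $W=0$ for $|\xi|^2<0.9\gamma$. So $W$ vanishes in the whole ball, and for $0<|\xi|^2\leq1.5\gamma$,
$$|\widehat u(t,\xi)|=\frac{|\widehat\omega(t,\xi)|}{|\xi|}\leq\int_t^\infty e^{(s-t)|\xi|^2}|\widehat F(s,\xi)|ds\leq Ce^{-1.9\gamma t}.$$
Splitting the frequencies in \eqref{energy} as in \cite{S85} gives $\frac{d}{dt}\|u\|_{L^2}^2+3\gamma\|u\|_{L^2}^2\leq Ce^{-3.8\gamma t}$. Thus $\|u(t)\|_{L^2}=O(e^{-1.5\gamma t})$. Repeating the argument, we see that $u$ decays faster than every exponential.

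We conclude with the Dirichlet quotient argument of \cite{BT}. As long as $u\neq0$, the quotient $Q=\|\nabla u\|_{L^2}^2/\|u\|_{L^2}^2$ satisfies
$$\frac12Q'=-\frac{\|(\Delta+Q)u\|_{L^2}^2+\langle F,(\Delta+Q)u\rangle}{\|u\|_{L^2}^2}\leq\frac{\|F\|_{L^2}^2}{4\|u\|_{L^2}^2}\leq\frac14\|u\|_{L^\infty}^2Q.$$
By \eqref{classical}, $Q$ is bounded, so $\|u(t)\|_{L^2}\geq e^{-Ct}\|u_0\|_{L^2}$. Therefore $u_0=0$.
\end{proof}

\section{Correction of Data by Beltrami Packets}

Let $(e',e'',e)$ be a positively oriented orthonormal basis and let $\mu\in[2\lambda,3\lambda]$. The plane wave
$$b_{\mu,e}(x)=e'\sin(\mu e\cdot x)+e''\cos(\mu e\cdot x)$$
satisfies $\curl b_{\mu,e}=\mu b_{\mu,e}$ and $|b_{\mu,e}|=1$. For a real function $\varphi$ with $\widehat\varphi\in C_0^\infty$, define the \textit{packet}
$$P=P[\varphi,e,\mu,R]=2\mu R^{-\frac32}\,\Pi_+\big(\varphi(x/R)\,b_{\mu,e}\big).$$
Its spectrum lies within $O(1/R)$ of $\pm\mu e$, and $\|P\|_{L^2}\leq6\lambda\|\varphi\|_{L^2}$. View the symbol of $e^{t\Delta}\Pi_+$ as a function of $R(\xi\mp\mu e)$. On bounded sets it differs from its value at $\pm\mu e$ by $O(R^{-1}e^{-3\lambda^2t})$, with all derivatives. Since $\Pi_+b_{\mu,e}=b_{\mu,e}$, for large $R$ and all $j,N$ we get
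\begin{align}
|\nabla^je^{t\Delta}P|&\lesssim R^{-\frac32}e^{-3\lambda^2t}\langle x/R\rangle^{-N},\label{P1}\\
\big|e^{t\Delta}P-2\mu R^{-\frac32}e^{-\mu^2t}\varphi(x/R)b_{\mu,e}\big|&\lesssim R^{-\frac52}e^{-3\lambda^2t}\langle x/R\rangle^{-N}.\label{P2}
\end{align}

The tensor $b_{\mu,e}\otimes b_{\mu,e}$ is $\frac12(I-e\otimes e)$ plus terms of frequency $\pm2\mu e$. A Schwartz function whose spectrum avoids the origin has vanishing moments. Hence \eqref{stress}, \eqref{P1}, \eqref{P2} and $\Delta h=0$ give
\begin{equation}\label{P3}
R^2\cM_{h_R}(e^{t\Delta}P,e^{t\Delta}P)=\Lambda_{\varphi,e}(h)+O(R^{-1}),
\end{equation}
where
$$\Lambda_{\varphi,e}(h)=-\int\varphi^2(e\cdot\nabla)^2h\,dx.$$
For the same reason, if $P$ and $P'$ have different values of $\mu$, then for large $R$
\begin{equation}\label{P4}
\cM_{h_R}(e^{t\Delta}P,e^{t\Delta}P')=0.
\end{equation}

Let $\cH_n$ be the span of the real homogeneous harmonic polynomials of degrees $2,\dots,n$, with a fixed norm. Although the stress of a packet is nonnegative, packets produce every functional on $\cH_n$.

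\begin{prop}\label{prop-4}
There are finitely many pairs $(\varphi_i,e_i)$ and continuous functions $q_i:\cH_n^*\to[0,\infty)$, depending only on $n$, such that
$$\sum_iq_i(\ell)\Lambda_{\varphi_i,e_i}=\ell,\qquad q_i(\ell)\leq C_n|\ell|\qquad\text{for all }\ell\in\cH_n^*.$$
\end{prop}
\begin{proof}
Suppose that the convex cone generated by the $\Lambda_{\varphi,e}$ is not all of $\cH_n^*$. Then some nonzero $h\in\cH_n$ satisfies $\Lambda_{\varphi,e}(h)\geq0$ for all $\varphi$ and $e$. The sum of these numbers over an orthonormal basis is $-\int\varphi^2\Delta h\,dx=0$, so they all vanish. Letting $\varphi^2$ concentrate at an arbitrary point, we find $\nabla^2h=0$, a contradiction. Now fix a basis $\{\ell_j\}$ of $\cH_n^*$ and write each of $\pm\ell_j$ as a nonnegative combination of the generators. Expanding $\ell$ by the positive and negative parts of its coordinates gives the $q_i$.
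\end{proof}

We next remove the moments of one more degree.

\begin{prop}\label{prop-5}
Let $n\geq2$, and let $u$ be a nondegenerate admissible solution with free datum $g$. Suppose that $\cM_h(u,u)=0$ for $h\in\cH_{n-1}$, where $\cH_1=\{0\}$. Put $\eta=R^{1-n/2}$. For all large $R$ there is a nondegenerate admissible solution
$$u'=u+v+z,\qquad v=e^{t\Delta}g',$$
with free datum $g+g'$, such that $\cM_h(u',u')=0$ for $h\in\cH_n$. The spectrum of $g'$ lies in $\{\frac32\lambda\leq|\xi|\leq4\lambda\}$, and with constants independent of $R$,
\begin{equation}\label{step}
|\nabla^jv|\leq C_{j,N}\,\eta R^{-\frac32}e^{-3\lambda^2t}\langle x/R\rangle^{-N},\qquad \|z\|_{n,R}\leq C\eta R^{-\frac32}.
\end{equation}
If $n=2$, then $\|g'\|_{H^k}\leq C_k\lambda\|u\|_{L^2_tL^2}$, where $C_k$ depends only on $k$.
\end{prop}
\begin{proof}
Define $\ell_0\in\cH_n^*$ by $\ell_0(h)=\cM_h(u,u)$. We may assume $\ell_0\neq0$. Since $\ell_0$ vanishes in degrees below $n$,
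\begin{equation}\label{l0}
R^n\cM_{h_R}(u,u)=\ell_0(h).
\end{equation}

We first choose packets that do not affect the moments at the linear level. For a linear combination $P$ of packets, define $T(P)\in\cH_n^*$ by
$$T(P)(h)=\cM_h(u,y)+\cM_h(y,u),\qquad y=(I-\cL_u)^{-1}e^{t\Delta}P.$$
This is well defined by Proposition \ref{prop-2}, and it is linear in $P$. Let $J=1+\dim\cH_n$. Fix distinct numbers $\mu_{ij}\in[2\lambda,3\lambda]$, where $1\leq j\leq J$ and $i$ is as in Proposition \ref{prop-4}. For each $i$ and each large $R$, the $J$ functionals $T(P[\varphi_i,e_i,\mu_{ij},R])$ are linearly dependent. So there are real numbers $c_{ij}$, depending on $R$, with
$$\sum_jc_{ij}^2=1,\qquad T(P_i)=0,\qquad P_i=\sum_jc_{ij}P[\varphi_i,e_i,\mu_{ij},R].$$
For $\ell$ in the ball $\mathbb B=\{|\ell+\ell_0|\leq|\ell_0|\}$, set
$$g'=\eta\sum_i\sqrt{q_i(\ell)}\,P_i,\qquad v=e^{t\Delta}g'.$$
Then $T(g')=0$. All estimates below are uniform in $\ell\in\mathbb B$ and in large $R$. The first bound in \eqref{step} is \eqref{P1}. Together with \eqref{w1} it gives
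\begin{equation}\label{v}
\|v\|_{n,R}\lesssim\eta,\qquad \|\cB(v,y)\|_{n,R}+\|\cB(y,v)\|_{n,R}\lesssim\eta R^{-\frac32}\|y\|_X\quad(y\in X).
\end{equation}

Next we solve the equation. The field $u'=u+w$, with $w=v+z$, satisfies \eqref{IE} with free datum $g+g'$ exactly when
$$z=(I-\cL_u)^{-1}\big[\cL_uv+\cB(v+z,v+z)\big].$$
Recall that $\eta\leq1$. By \eqref{w1}, \eqref{w2} and \eqref{v}, for large $R$ the right hand side is a contraction on a ball $\{\|z\|_{n,R}\leq C\eta R^{-3/2}\}$. Its fixed point depends continuously on $\ell$. By \eqref{e4},
$$\|\cL_{u'}-\cL_u\|\lesssim\|v\|_Y+\|z\|_X\lesssim R^{-\frac32},$$
so $u'$ is nondegenerate.

Now we compute the moments. Let $y=(I-\cL_u)^{-1}v$ and $r=w-y$. Then
$$r=(I-\cL_u)^{-1}\big[\cB(v,w)+\cB(z,w)\big],\qquad \|r\|_{n,R}\lesssim\eta^2R^{-\frac32}.$$
For $h\in\cH_n$ of norm one, write $\cM=\cM_{h_R}$ and expand:
\begin{align*}
\cM(u',u')={}&\cM(u,u)+T(g')(h_R)+\cM(v,v)\\
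&+\big[\cM(u,r)+\cM(r,u)+\cM(v,z)+\cM(z,w)\big].
\end{align*}
The second term is zero. By \eqref{P3}, \eqref{P4} and Proposition \ref{prop-4}, the third is $R^{-n}(\ell(h)+O(R^{-1}))$. By \eqref{Mb}, the bracket is $O(\eta^2R^{-5/2})=O(R^{-n-1/2})$. In view of \eqref{l0}, the functional $\Phi(\ell):h\mapsto R^n\cM_{h_R}(u',u')$ therefore satisfies
$$\Phi(\ell)=\ell_0+\ell+O(R^{-\frac12}).$$
For large $R$ the continuous map $\ell\mapsto\ell-\Phi(\ell)$ sends $\mathbb B$ into itself. Brouwer's theorem gives an $\ell$ with $\Phi(\ell)=0$. Since $h\mapsto h_R$ is a bijection of $\cH_n$, this is the required solution.

Finally let $n=2$. Then $\eta=1$, and \eqref{stress} gives $|\ell_0|\leq C\|u\|_{L^2_tL^2}^2$ with an absolute constant. Each $P_i$ has $H^k$ norm at most $C_k\lambda$, which proves the last assertion.
\end{proof}

Iterating this step removes the whole tail.

\begin{prop}\label{prop-6}
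Let $u$ be a nondegenerate admissible solution with free datum $g$, and let $\varepsilon>0$. There is an admissible solution $\tilde u$ with $\tilde u(0)\in\cS$, whose free datum differs from $g$ by a field with spectrum in $\{|\xi|\geq\frac32\lambda\}$. Moreover $\tilde u=u+v+z$, where
$$\|z\|_X\leq\varepsilon,\qquad \|v(t)\|_{W^{k,\infty}}\leq\varepsilon e^{-3\lambda^2t},\qquad \|v(0)\|_{H^k}\leq C_k\lambda\|u\|_{L^2_tL^2}.$$
\end{prop}
\begin{proof}
Put $u^{(1)}=u$, and obtain $u^{(n)}=u^{(n-1)}+e^{t\Delta}g_n+z_n$ from Proposition \ref{prop-5} with $R=R_n$. Choose $R_2$ so large that $v=e^{t\Delta}g_2$ has the stated bounds and $\|z_2\|_X\leq\varepsilon/2$. Let $n\geq3$ and $m=(n-3)/2$. Since $\langle x\rangle^m\leq R^m\langle x/R\rangle^n$, \eqref{step} gives
$$\|u^{(n)}-u^{(n-1)}\|_{m,1}+\sum_{j\leq n}\|\langle x\rangle^m\nabla^jg_n\|_{L^2}\leq CR_n^{m+1-\frac n2}=CR_n^{-\frac12}.$$
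Here $C$ depends on $n$ and $u^{(n-1)}$, but not on $R_n$. Choose $R_n$ so that the right hand side is at most $2^{-n}\varepsilon$. Then $\sum g_n$ converges in $\cS$, and $u^{(n)}$ converges in every norm $\|\cdot\|_{m,1}$. By \eqref{e1} and \eqref{e4}, the limit $\tilde u$ is admissible with free datum $g+\sum g_n$. By \eqref{Mb}, $\cM_h(\tilde u,\tilde u)=0$ for $h$ in every $\cH_n$. Proposition \ref{prop-3}(i) gives $\tilde u(0)\in\cS$.
\end{proof}

\section{Constructing Solutions near Large Flows}

It remains to find nondegenerate admissible solutions close to the flows in Theorems \ref{thm-1} and \ref{thm-2}. These flows are not small, so the invertibility of $I-\cL_u$ needs an argument in each case.

\begin{proof}[Proof of Theorem \ref{thm-1}]
Take $\lambda=1$ and $k=j+2$. A bounded solution of $\curl b=b$ has spectrum in the unit sphere, so its derivatives are controlled by its supremum. We may therefore replace $b$ by any nonzero field of the same kind that is uniformly close to it. We do this twice.

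First, average the rotated fields $O^{-1}b(Ox)$ against a polynomial approximate identity on $SO(3)$. Since $b$ vanishes at infinity, these averages converge to $b$ uniformly. They satisfy the same equation, and their components solve the Helmholtz equation and contain finitely many spherical harmonics. They are thus finite combinations of the functions $j_l(|x|)Y_{lm}(x/|x|)$, where $j_l$ is the spherical Bessel function. So we may assume that
\begin{equation}\label{herglotz}
b(x)=\int_{\mathbb S^2}\beta(\sigma)e^{ix\cdot\sigma}d\sigma,\quad \beta\in C^\infty(\mathbb S^2),\qquad |\nabla^lb(x)|\leq\frac{C_l}{\langle x\rangle}\quad(l\geq0).
\end{equation}

Second, we arrange that $I-\cL_U$ is invertible for $U=e^{-t}b$. We claim that $\cL_U^{\lo}$ is compact. Let $\|w\|_X\leq1$, and put
$$f=\chi\PP(U\times\curl w+w\times U),\qquad y(t)=\cL_U^{\lo}w(t)=-\int_0^\infty e^{-s\Delta}f(t+s)ds.$$
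Multiplication by a continuous function vanishing at infinity, followed by $\chi$, is compact on $L^2$. So $e^{1.9t}f(t)$ stays in a compact subset of $L^2$ independent of $t$ and $w$. Since $f$ has spectrum in $\{|\xi|^2\leq1.4\}$, the same is true of $e^{1.9t}y(t)$, and $e^{1.9t}\partial_ty$ is bounded in $L^2$. As $a=0.9$, the Arzel\`a-Ascoli theorem proves the claim.

By \eqref{e5}, $(I-\tau\cL_U^{\hi})^{-1}$ is an entire function of $\tau$ on the complexification of $X$, and
$$I-\tau\cL_U=(I-\tau\cL_U^{\hi})\big(I-A(\tau)\big),\qquad A(\tau)=\tau(I-\tau\cL_U^{\hi})^{-1}\cL_U^{\lo}.$$
We use the analytic Fredholm theorem \cite{St}: if $A(\tau)$ is an entire family of compact operators on a Banach space and $I-A(\tau)$ is invertible for one $\tau$, then it is invertible outside a discrete set. Here $A(0)=0$. Replacing $b$ by $\tau b$, for a suitable real $\tau$ arbitrarily close to $1$, we may assume that $I-\cL_U$ is invertible.

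We now spread $b$ over a thin shell, following \cite{LLZ}. Let $\psi\in C^\infty(\R)$ be supported in $[0,1]$ and positive in $(0,1)$, with $\int\psi=1$. For small $\delta>0$ put
\begin{align*}
g(x)&=\int\psi(s)\,b\big((1+\delta s)x\big)ds,\\
V(t,x)&=e^{t\Delta}g=\int\psi(s)\,e^{-(1+\delta s)^2t}\,b\big((1+\delta s)x\big)ds.
\end{align*}
By \eqref{herglotz}, $\widehat g$ is smooth and supported in $\{1\leq|\xi|\leq1+\delta\}$, and its support meets the unit sphere. Also $g=\Pi_+g$. Since $b$ and its derivatives vanish at infinity,
\begin{equation}\label{VU}
\sup_{t\geq0}e^{0.9t}\|V-U\|_{W^{k,\infty}}+\|V-U\|_Y\to0\qquad\text{as }\delta\to0.
\end{equation}
By \eqref{e4}, $(I-\cL_V)^{-1}$ is bounded uniformly for small $\delta$.

The energy of $V$ is not bounded as $\delta\to0$, but its nonlinearity is small. Indeed, \eqref{herglotz} gives
$$|\nabla^lV|\leq C_le^{-t}\langle x\rangle^{-1},\qquad |\nabla^l(\curl V-V)|\leq C_l\delta e^{-t}\langle x\rangle^{-1}.$$
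Since $V\times\curl V=V\times(\curl V-V)$ and $\langle x\rangle^{-2}\in L^2(\R^3)$, \eqref{e3} yields $\|\cB(V,V)\|_X\leq C\delta$. By \eqref{e4} and the contraction principle, the equation
$$w=(I-\cL_V)^{-1}\big[\cB(V,V)+\cB(w,w)\big]$$
has a solution with $\|w\|_X\leq C\delta$. Then $V+w$ is an admissible solution with free datum $g$, and for small $\delta$ it is nondegenerate.

Apply Proposition \ref{prop-6} to $V+w$. We obtain a solution $u=V+w+v+z$ with $u(0)\in\cS$. It has Beltrami decay at frequency $1$ by Proposition \ref{prop-3}(ii), with $g_*=g$. Finally, $H^k\subset W^{j,\infty}$. By \eqref{VU} and the bounds on $w$, $v$ and $z$, the quantity $\sup_te^{0.9t}\|u-U\|_{W^{j,\infty}}$ can be made as small as we wish.
\end{proof}

For a general global solution, invertibility comes instead from the factor $\lambda^{1/2}$ in \eqref{e5}.

\begin{proof}[Proof of Theorem \ref{thm-2}]
Let $\bar u$ be the solution with initial value $\bar u_0$. By \eqref{classical},
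$$M=\|\bar u\|_{L^\infty_tH^k}+\|\nabla\bar u\|_{L^2_tH^k}<\infty.$$
In this proof $C$ depends only on $k$ and $M$. It is enough to obtain $\|u_0-\bar u_0\|_{H^k}\leq C\varepsilon$ for all small $\varepsilon$. By \eqref{e5} and two Neumann series, for all small $\lambda$,
\begin{equation}\label{inv}
\|(I-\cL_U)^{-1}\|\leq C\qquad\text{whenever }\|U\|_X\leq3M+1.
\end{equation}

Let $\theta(t)$ be a smooth cut-off equal to $1$ on $[0,T]$ and to $0$ on $[T+1,\infty)$, with $0\le\theta\le1$ and $|\theta'|\leq2$. Put $V=\theta\bar u$ and assume $\lambda^2(T+1)\leq\varepsilon^2\leq1$. Then $\|V\|_X\leq3M$, and
$$\partial_tV-\Delta V=\PP(V\times\curl V)+f,\qquad f=\theta'\bar u+(\theta-\theta^2)\PP(\bar u\times\curl\bar u).$$
Since $V$ vanishes for large $t$, applying $\cK$ gives
$$V=e^{t\Delta}(1-\chi)\bar u_0+\cB(V,V)+\cK f.$$
The field $f$ is supported in $T\leq t\leq T+1$. By \eqref{e3} and the proof of \eqref{e4},
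$$\|\cK f\|_X\leq C\Big(\sup_{t\geq T}\|\bar u(t)\|_{H^k}+\|\nabla\bar u\|_{L^2(T,\infty;H^k)}\Big).$$
Using \eqref{classical}, we fix $T$, independent of $\lambda$, so that the right hand side is at most $\varepsilon$. From now on $\lambda$ is any number satisfying the two smallness conditions above.

Choose a divergence-free $\phi\in\cS$ with $\|\phi-\bar u_0\|_{H^k}\leq\varepsilon$. Choose $g_*=\Pi_+g_*\in\cS$ with $\|g_*\|_{H^k}\leq\varepsilon$, such that the minimum of $|\xi|$ on its spectrum is $\lambda$. Let $g=g_*+(1-\chi)\phi$. The field $V+w$ solves \eqref{IE} with this free datum exactly when
$$w=(I-\cL_V)^{-1}\big[e^{t\Delta}\big(g-(1-\chi)\bar u_0\big)-\cK f+\cB(w,w)\big].$$
By \eqref{e1}, \eqref{e4} and \eqref{inv}, for small $\varepsilon$ the contraction principle gives a solution with $\|w\|_X\leq C\varepsilon\leq1$. By \eqref{inv}, $V+w$ is nondegenerate. Moreover,
$$\lambda\|V+w\|_{L^2_tL^2}\leq\lambda(T+1)^{\frac12}M+\lambda(2a)^{-\frac12}\|w\|_X\leq C\varepsilon.$$
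Proposition \ref{prop-6} now gives an admissible solution $u=V+w+v+z$ with $u(0)\in\cS$ and
$$\|u(0)-\bar u_0\|_{H^k}\leq\|w\|_X+\|v(0)\|_{H^k}+\|z\|_X\leq C\varepsilon.$$
By Proposition \ref{prop-3}(ii), it has Beltrami decay at frequency $\lambda$.
\end{proof}

\end{document}
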